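\documentclass[11pt,oneside]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\calT}{\mathcal T}
\newcommand{\calC}{\mathcal C}

\title{The complexity of closed Seifert manifolds\\ with hyperbolic base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed Seifert manifold, orientable or not, whose base orbifold is hyperbolic and has underlying surface $F$. We show that the complexity of $M$ is at least $6(1-\chi(F))$, plus $c(L(p,q))+4$ for each exceptional fibre of type $(p,q)$ with $p\geqslant3$, plus $3$ for each one of order $2$. This holds if $\chi(F)\leqslant0$, or if there are at least $45$ exceptional fibres ($23$ suffice in the non-orientable case). For non-orientable manifolds in this range, the conjectured formula for the complexity therefore follows from Matveev's conjecture on lens spaces. We obtain the exact complexity unconditionally for any number of exceptional fibres of the types for which that conjecture is known. For the remaining non-orientable manifolds the lower bound holds up to an error of $3$.
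\end{abstract}

\section*{Introduction}

Matveev's complexity $c(M)$ of a closed $\mathbb P^2$-irreducible 3-manifold, other than $S^3$, $\RP^3$ and $L(3,1)$, is the least number of tetrahedra in a triangulation of $M$ \cite{Mat90,MP02}. A census computes it for finitely many manifolds, and what one hopes to learn from a census is a formula valid for a whole geometry. Amendola and Martelli \cite{AM} listed the eight non-orientable manifolds with $c\leqslant7$, two of which are of type $\mathbb H^2\times\mathbb R$. The list has since been extended by computer (see \cite{Bu}), and the Seifert manifolds in it all obey one formula. Cattabriga, Matveev, Mulazzani and Nasybullov \cite{CMMN} proved that this formula is always an upper bound, and conjectured that it is exact. The corresponding bound and conjecture for orientable Seifert manifolds are due to Martelli and Petronio \cite{MP04}.

The formula has one term for the base and one for each exceptional fibre. Up to a constant, the term of a fibre is the conjectured complexity of a lens space. We prove the matching lower bound, with the true complexities of these lens spaces in place of the conjectured ones. Table~\ref{table} summarizes the outcome. In particular, the complexity of a non-orientable manifold of type $\mathbb H^2\times\mathbb R$ is now known exactly whenever its exceptional fibres have order at most $13$, except over two base surfaces with few cone points.

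\begin{table}[ht]
\centering
\begin{tabular}{l|c|c}
 & lower bound & upper bound \cite{CMMN,MP04}\\ \hline\hline
\multicolumn{3}{c}{non-orientable}\\ \hline
$\chi(F)\leqslant0$ or $k\geqslant23$ & $C$ & $C$\\
$\chi(F)=1$ and $k\leqslant22$ & $C-3$ & $C$\\ \hline\hline
\multicolumn{3}{c}{orientable, with twisting number $t$}\\ \hline
$\chi(F)\leqslant0$ or $k\geqslant45$ & $C$ & $C+\max\{0,t-1+\chi(F)\}$\\ \hline
\end{tabular}
\caption{Bounds on $c(M)$ when all $k$ exceptional fibres are sharp, in the sense of Section~\ref{main:sec}. Here $C=6(1-\chi(F))+\sum_i(s(p_i,q_i)+1)$.}\label{table}
\end{table}

Exact values for infinite families of closed manifolds were obtained by Jaco, Rubinstein and Tillmann \cite{JRT09,JRT11}, by the same authors with Spreer \cite{JRST}, and by Hobkirk and Spreer \cite{HS}. Those families consist of lens spaces and orientable small Seifert manifolds, and the proofs use surfaces dual to torsion classes. Estimates up to a multiplicative constant are due to Lackenby and Purcell \cite{LP} for elliptic and Sol manifolds, and to Jackson \cite{Ja} for Seifert manifolds with boundary.

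Our starting point is Matveev's operation of cutting a spine along a normal surface \cite{Mat90,MatBook}. The cut destroys one vertex for each tetrahedron that contains quadrilaterals. These tetrahedra are the crossings of the branch locus of a Floyd--Oertel branched surface \cite{FO}, and they split into the prisms of Jaco and Rubinstein \cite{JR}. The new ingredient is a parity argument that counts them when the surface is vertical. We also use the double covering inequality of \cite{AM}, and prove an analogue for cyclic coverings which borrows its strategy.

Section~\ref{main:sec} states the main theorem and deduces it from a proposition and a lemma. The proposition is proved in Sections~\ref{cut:sec} and~\ref{paired:sec}, and the lemma in Section~\ref{long:sec}. Two auxiliary proofs are placed in the Appendix.

\section{Main statement}\label{main:sec}

We use Seifert manifolds in the sense of Scott \cite{Sco}, so the base orbifold of a closed non-orientable one may have mirror circles as well as cone points. We denote by $F$ the underlying surface of the base, whose boundary consists of the mirror circles. We denote by $(p_1,q_1),\ldots,(p_k,q_k)$, with $0<q_i<p_i$, the types of the isolated exceptional fibres. Apart from the four flat ones, the closed non-orientable $\mathbb P^2$-irreducible Seifert manifolds all have hyperbolic base.

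Let $s(p,q)$ be the sum of the partial quotients of the continued fraction of $p/q$, and set
$$\ell(2,1)=-1,\qquad \ell(p,q)=c(L(p,q))\quad\text{for }p\geqslant3.$$
One has $\ell(p,q)\leqslant s(p,q)-3$, and Matveev's conjecture \cite{MatBook} asserts equality. Call $(p,q)$ \emph{sharp} if equality holds. The following pairs are known to be sharp, with $q$ read modulo $p$:
\begin{itemize}
\item all pairs with $s(p,q)\leqslant13$, hence all with $p\leqslant13$, by the census up to complexity $9$ \cite{MP04};
\item $(2n,\pm1)$ by \cite{JRT09}, $(4n,2n\pm1)$ by \cite{JRT11}, and $(3n,\pm1)$ by \cite{HS}.
\end{itemize}

\begin{teo}\label{main:teo}
Let $M$ be a closed Seifert manifold with hyperbolic base. Suppose that $\chi(F)\leqslant0$, or that $k\geqslant45$, or that $M$ is non-orientable and $k\geqslant23$. Then
$$c(M)\geqslant 6(1-\chi(F))+\sum_{i=1}^k\big(\ell(p_i,q_i)+4\big).$$
For every other non-orientable $M$ with hyperbolic base, the inequality holds with its right-hand side decreased by $3$.
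\end{teo}

An orientable $M$ can be written as $\big(F,(p_1,q_1),\ldots,(p_k,q_k),t\big)$ with twisting number $t\geqslant-k/2$. For the manifolds in the first part of the theorem, the upper bounds in Table~\ref{table} are proved in \cite{MP04} and \cite{CMMN}. (The formula in \cite{CMMN} is written using the capped surface and the number of mirror circles.) This gives the following.

\begin{cor}\label{main:cor}
Let $M$ satisfy the hypotheses of the first part of Theorem~\ref{main:teo}, and suppose that all the pairs $(p_i,q_i)$ are sharp. If $M$ is non-orientable, or if it is orientable with $t\leqslant1-\chi(F)$, then
$$c(M)=6(1-\chi(F))+\sum_{i=1}^k\big(s(p_i,q_i)+1\big).$$
\end{cor}

The condition on $t$ holds whenever the Euler number vanishes, so the corollary applies to all manifolds of type $\mathbb H^2\times\mathbb R$ with such a base and such fibres. For example, a non-orientable $M$ with $\chi(F)=0$ and a single exceptional fibre $(2n,1)$ has complexity $2n+7$.

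\begin{rem}
Three things are not proved here. We do not prove Matveev's conjecture, which is why the corollary assumes sharpness. We leave a gap of $3$ for non-orientable manifolds over $\RP^2$ and over the mirrored disc with at most $22$ cone points. Finally, our bound does not detect the extra term that appears for orientable manifolds of large Euler number.
\end{rem}

\paragraph{Ingredients}
Set
$$\beta(M)=-6\chi(F)+\sum_i\big(\ell(p_i,q_i)+4\big),\qquad \tau(M)=k-2\chi(F).$$
The first part of the theorem says that $c(M)\geqslant\beta(M)+6$. Most of the paper is spent on the next statement.

\begin{prop}\label{main:prop}
Let $M$ be a closed orientable Seifert manifold whose base is hyperbolic, and is neither $S^2$ with three cone points nor $\RP^2$ with two. Then
$$c(M)\geqslant\beta(M)+\min\{6,\ \tau(M)/8\}.$$
\end{prop}

Two lemmas transfer this estimate along coverings. The first is proved in Section~\ref{long:sec}, and the second is \cite[Lemma~1.3]{AM}.

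\begin{lemma}\label{five:lem}
Let $M$ be closed, orientable and irreducible, and let $0\neq\varphi\in H^1(M;\mathbb Z)$. Some minimal triangulation of $M$ has an edge $e$ with $\varphi(e)\neq0$ that lies in at least five distinct tetrahedra.
\end{lemma}

\begin{lemma}[Amendola--Martelli]\label{AM:lem}
If $M$ is closed, non-orientable and $\mathbb P^2$-irreducible, its orientable double covering satisfies $c(\widetilde M)\leqslant2c(M)-5$.
\end{lemma}

\paragraph{Spines and triangulations}
A polyhedron is \emph{simple} if the link of each point embeds in the complete graph $K_4$, and its \emph{vertices} are the points whose link is $K_4$. The complexity of a closed $M$ is the least number of vertices of a simple polyhedron whose complement is an open ball, or equivalently a disjoint union of open balls \cite{MatBook}.

Triangulations are allowed to have self-identifications. Let $M$ be closed, orientable and irreducible, with infinite fundamental group. A minimal triangulation of $M$ has one vertex and no edges of degree $1$ or $2$. Moreover none of its faces is a \emph{cone}, that is, a face with two edges identified by folding at their common endpoint \cite[Sections 5 and 6]{JR}.

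\begin{proof}[Proof of Theorem~\ref{main:teo}]
Suppose first that $M$ is orientable. If $\tau(M)>40$, Proposition~\ref{main:prop} gives $c(M)\geqslant\beta(M)+6$, since both sides are integers. This covers the case $k\geqslant45$.

If $\chi(F)\leqslant0$, then $\tau(M)\geqslant1$ and $H^1(F;\mathbb Z)\neq0$. Let $\varphi$ be the pull-back of a primitive class. Lemma~\ref{five:lem} gives a triangulation with $n=c(M)$ tetrahedra and an edge $e$. Choose a prime $m>40$ not dividing $\varphi(e)$, and let $M_m$ be the associated cyclic covering of degree $m$. It is pulled back from a covering of $F$, so $\beta(M_m)=m\beta(M)$ and $\tau(M_m)=m\tau(M)>40$.

The lifts of $e$ form a cycle through all $m$ vertices of the lifted triangulation. From the dual polyhedron, delete the faces dual to $m-1$ of these lifts. This leaves a spine of $M_m$ with at most $mn-5(m-1)$ vertices. Hence
$$m\beta(M)+6\leqslant c(M_m)\leqslant mn-5(m-1),$$
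which gives $n>\beta(M)+5$.

Now let $M$ be non-orientable. A fibred solid torus is orientable, so it lifts to two copies of itself in $\widetilde M$. Thus the base of $\widetilde M$ has $2k$ cone points and an underlying surface of Euler characteristic $2\chi(F)$, and $\beta(\widetilde M)=2\beta(M)$. If $\chi(F)\leqslant0$ or $k\geqslant23$, the orientable case and Lemma~\ref{AM:lem} give $2c(M)-5\geqslant2\beta(M)+6$. Therefore $c(M)\geqslant\beta(M)+6$.

In the remaining cases $\widetilde M$ fibres over $S^2$ with at least four cone points. Proposition~\ref{main:prop} gives $2c(M)-5\geqslant2\beta(M)$, so $c(M)\geqslant\beta(M)+3$.
\end{proof}

\section{Cutting along vertical surfaces}\label{cut:sec}

In this section and the next, all 3-manifolds are orientable, and ``fibre'' means regular fibre unless otherwise stated.

\paragraph{Blocks}
A \emph{block} is a compact Seifert manifold $N$, possibly disconnected, together with finitely many disjoint vertical annuli in $\partial N$, called \emph{cusps}. The closures of the other regions of $\partial N$ are the \emph{sides}; they are annuli or tori. We require closed components to have hyperbolic base, and toric sides to be incompressible.

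In each component, which is irreducible, the fibre has infinite order and generates a normal subgroup. So if a curve in an incompressible vertical torus is homotopic in $N$ to a power of the fibre, it is homotopic to that power within the torus. We extend the definition of $\beta$ by
$$\beta(N)=-6\chi(F)+3\,\#\{\text{cusps}\}+\sum_i\big(\ell(p_i,q_i)+4\big).$$

A block can be cut in three ways:
\begin{itemize}
\item along an incompressible vertical torus, whose two copies become sides;
\item along a vertical annulus with boundary in the cusps, whose two copies become sides;
\item along a vertical annulus with boundary in the sides, whose two copies become cusps.
\end{itemize}
In the last two cases $\chi(F)$ grows by one and the number of cusps grows by two. All three operations thus preserve both $\beta$ and $\chi(F)-\frac12\#\{\text{cusps}\}$.

The following blocks are called \emph{elementary}.
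\begin{itemize}
\item The \emph{plain monogon}, the \emph{bigon} and the \emph{triangle} fibre over a disc without cone points and have $1$, $2$ and $3$ cusps. Their values of $\beta$ are $-3$, $0$ and $3$.
\item The \emph{exceptional monogon} of type $(p,q)$ fibres over a disc with one cone point and has one cusp. Here $\beta=\ell(p,q)+1$.
\item The \emph{crown} fibres over an annulus without cone points and has one cusp. Here $\beta=3$.
\end{itemize}

\paragraph{Skeleta}
A \emph{skeleton} of $N$ is a compact polyhedron $P$ with two properties. First, $P$ meets $\partial N$ transversely in the cores of the cusps, and every other point of $P$ has as link a circle, a $\theta$-graph or $K_4$. Second, a regular neighbourhood $U$ of $P$ meets $\partial N$ in the cusps, and its complement consists of a collar on the sides and some balls. The faces of $P$ need not be discs. We write $V(P)$ for the number of vertices and $S(P)$ for the singular set, a union of 4-valent graphs and circles. The frontier of $U$ is identified with the union of the sides and some spheres.

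Along an edge or circle of $S(P)$, the neighbourhood $U$ has a triangular cross-section with three corners. Around a vertex it is a truncated tetrahedron with four corners. The preimage of $S(P)$ in the frontier of $U$ is a graph $G(P)$. It has a \emph{lane} running along each corner of each singular edge or circle, and a trivalent node in each corner of each tetrahedron.

A \emph{vertical cycle} is a simple closed curve in $G(P)$ that is homotopic in $N$ to the fibre. It lies on a side, and is isotopic there to a fibre. We denote by $b(P)$ the largest number of disjoint vertical cycles. The next lemma is proved in the Appendix.

\begin{lemma}\label{elem:lem}
Let $P$ be a skeleton of an elementary block $N$.
\begin{enumerate}
\item If $N$ is a triangle, each side contains a vertical cycle. If moreover $V(P)=0$, some singular circle has three lanes that are vertical cycles.
\item If $N$ is an exceptional monogon with $p\geqslant3$, its side contains a vertical cycle, and $V(P)\geqslant\ell(p,q)$.
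\item In all cases $V(P)+b(P)\geqslant\beta(N)$.
\end{enumerate}
\end{lemma}

\paragraph{Normal surfaces}
A surface $\Sigma\subset U$ is \emph{normal} if it consists of sheets parallel to the faces of $P$, meets each triangular cross-section in arcs cutting off corners, and meets each tetrahedron in normal triangles and parallel quadrilaterals. Haken's procedure gives the following; see the Appendix.

\begin{lemma}\label{normal:lem}
Let $\Sigma$ be an incompressible vertical torus, or a family of disjoint vertical annuli with boundary in the cusps that cuts off no plain monogon. Then $\Sigma$ is isotopic to a normal surface, by an isotopy keeping $\partial\Sigma$ in the cusps.
\end{lemma}

Fix such a normal $\Sigma$, and let $N'$ be the block obtained by cutting along it. The neighbourhood $U$ falls into the following pieces: $I$-bundles between parallel sheets; a central piece along each singular edge or circle; a central piece in each tetrahedron without quadrilaterals; and two prisms in each tetrahedron with quadrilaterals. Their cores form a skeleton $P'$ of $N'$. The core of a prism is a singular arc without vertices, so
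$$V(P)-V(P')=\#\{\text{tetrahedra containing quadrilaterals}\}.$$

\paragraph{Passes}
The graph $G(P')$ has the same lanes as $G(P)$, each moved onto the innermost sheet in its corner, if there is one. The nodes of the tetrahedra without quadrilaterals persist.

Consider a tetrahedron $abcd$ containing $x>0$ quadrilaterals that separate $ab$ from $cd$. The prism at $ab$ joins the faces $abc$ and $abd$, and carries three arcs of $G(P')$. One runs through the corner $a$ and one through the corner $b$. The third crosses the quadrilateral nearest to $ab$, going from the corner $c$ of $abc$ to the corner $d$ of $abd$. We call this third arc a \emph{pass}, with \emph{thickness} $x$ and \emph{step} $cd$.

The other prism carries the \emph{opposite pass}, which goes from the corner $a$ of $acd$ to the corner $b$ of $bcd$. Projected to a single quadrilateral, the two passes join the two pairs of opposite sides, so they cross once.

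\paragraph{Shadows}
A sheet cutting off a corner has an \emph{outer} side, facing that corner, and an \emph{inner} side. An \emph{inner curve} is a closed curve made of passes and of arcs parallel to $G(P)$. Each of these arcs lies on the inner side of a sheet, not necessarily the innermost one, or on the frontier of $U$. Within a tetrahedron that sheet is required to be a triangle. Every cycle of $G(P')$ is an inner curve.

The \emph{depth} of an inner curve at a point of a lane is the number of sheets between it and the frontier of $U$, counting the one it lies on. The depth is constant between consecutive passes, and at both ends of a pass it is at least the thickness.

Let $\omega$ be an inner curve with at least one pass, and let $x$ be the least thickness of its passes. Its depth is everywhere at least $x$. We can therefore push $\omega$ outwards across $x$ sheets, starting with its own. The result is a closed curve on a copy of $\Sigma$, homotopic to $\omega$, which we call its \emph{shadow}.

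Outer sides of sheets miss $G(P')$, and so do the sides facing each other of two parallel quadrilaterals. Hence the shadow meets $G(P')$ only in this way: for each pass of $\omega$ of thickness $x$, it crosses the opposite pass once.

\begin{lemma}\label{parity:lem}
Let $\omega$ be an inner curve with one or two passes, homotopic in $N$ to a power of the fibre. Suppose that a vertical cycle $\sigma'$ of $P'$ contains the pass opposite to a pass of $\omega$ of least thickness. Then $\omega$ has two passes, they have the same thickness, and $\sigma'$ contains both opposite passes.
\end{lemma}
\begin{proof}
The shadow of $\omega$ meets $\sigma'$, so the two curves lie on the same torus or annulus. Both are homotopic there to powers of the fibre. They therefore cross an even number of times.
\end{proof}

\begin{lemma}\label{mono:lem}
We have $V(P)+b(P)\geqslant V(P')+b(P')$.
\end{lemma}
\begin{proof}
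Take $b(P')$ disjoint vertical cycles. Those without passes push back to cycles of $G(P)$ that use the same lanes. These are still vertical, and are disjoint because $G(P)$ is trivalent. So there are at most $b(P)$ of them.

Now divide each tetrahedron with quadrilaterals equally among those of its two passes that lie on our cycles. A cycle with two or more passes receives at least $1$. By Lemma~\ref{parity:lem}, a cycle with a single pass receives the whole tetrahedron. So at most $V(P)-V(P')$ of the cycles have passes.
\end{proof}

\paragraph{Decomposition into elementary blocks}
Call a hyperbolic base \emph{large} if it contains essential two-sided simple closed curves of arbitrarily large translation length. The bases allowed in Proposition~\ref{main:prop} are large, since they contain infinitely many isotopy classes of such curves. They remain large when a disc is removed.

\begin{lemma}\label{decomp:lem}
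Let $N$ be a connected block with large base, without cusps, and with at most one boundary torus. Let $P$ be a skeleton. Then $N$ can be cut into elementary blocks in three steps:
\begin{enumerate}
\item[\rm(i)] along a normal vertical torus;
\item[\rm(ii)] along one or two annuli, changing neither the vertices nor the graph of the skeleton;
\item[\rm(iii)] along a normal family of vertical annuli with boundary in the cusps.
\end{enumerate}
If $N$ is closed, the result contains no crown and at least $\tau(N)$ triangles.
\end{lemma}
\begin{proof}
(i) After any normal cut, a simple cycle of the new graph is homotopic to a loop in $S(P)$ that runs at most three times along each edge or circle. There are finitely many such loops. Choose an essential two-sided curve $\gamma$ in the base whose translation length exceeds that of all their projections. Cut along a normal torus over $\gamma$, obtaining a skeleton $P'$.

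An essential non-vertical cycle on either new side would project to a non-zero power of $\gamma$. So every essential cycle of $G(P')$ on these two sides is vertical.

(ii) Let $T$ be one of the two new sides. We claim that some face of $P'$ contains a two-sided simple closed curve that lifts to a vertical curve in $T\setminus G(P')$.

If $T$ contains a vertical cycle, then some boundary curve of a regular neighbourhood of $G(P')\cap T$ is vertical. It projects to a curve parallel to a boundary component of a face, as required.

Otherwise $T\setminus G(P')$ has a component $W$ of genus one, which covers a face with degree $1$ or $2$. In degree $1$ we project any vertical curve of $W$. In degree $2$ the face is a Klein bottle with holes, and $W$ is its orientation covering. The deck involution is homotopic in $N$ to the inclusion, so it preserves the vertical slope. Each of its two invariant slopes is represented by a lift of a two-sided simple closed curve in the Klein bottle. This proves the claim.

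The $I$-bundle over this curve extends through the collars to a properly embedded annulus. Its boundary curves are homotopic to the fibre, so they are vertical curves on sides. An incompressible annulus with vertical boundary is boundary-parallel or essential, and in either case it is vertical after an isotopy of the fibration \cite{Sco}. We cut the block along this annulus and the face along the curve. If the other new side is still a torus, we repeat the operation there.

(iii) Now every component has a cusp, and at most one boundary torus has none. In the base of each non-elementary component, take an ideal triangulation whose vertices are the cusps. Include in it a loop around each cone point, and a loop around the boundary circle without cusps if there is one. The annuli over these arcs cut the component into triangles, exceptional monogons and at most one crown. They can be made normal by Lemma~\ref{normal:lem}.

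For closed $N$, the invariance of $\chi(F)-\frac12\#\{\text{cusps}\}$ gives
$$2\chi(F)=\#\{\text{monogons}\}-\#\{\text{triangles}\},$$
and there are at least $k$ monogons.
\end{proof}

Lemmas~\ref{elem:lem}, \ref{mono:lem} and~\ref{decomp:lem} show that, for $N$ and $P$ as in Lemma~\ref{decomp:lem},
\begin{equation}\label{Vb:eq}
V(P)+b(P)\geqslant\beta(N).
\end{equation}

\begin{cor}\label{fibre:cor}
Let $M$ be as in Proposition~\ref{main:prop}. If an edge $e$ of a one-vertex triangulation of $M$ is isotopic to a fibre, the triangulation has at least $\beta(M)+6$ tetrahedra.
\end{cor}
\begin{proof}
Let $n$ be the number of tetrahedra and $P$ the dual spine. The exterior $N$ of $e$ is a block with large base and $\beta(N)=\beta(M)+6$. It is irreducible with incompressible boundary, so $\partial N$ is isotopic in $M\setminus e$ to a normal torus. Cut $P$ along this torus, and let $P_0$ be the resulting skeleton of $N$.

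The proof of Lemma~\ref{mono:lem} applies to the vertical cycles of $P_0$. Indeed, each of them has a pass, because $G(P)$ lies on a sphere. The homotopy from a cycle to its shadow takes place near $S(P)$, hence in $M\setminus e$, so the parity argument on $\partial N$ is valid. Therefore $n\geqslant V(P_0)+b(P_0)$, and \eqref{Vb:eq} concludes the proof.
\end{proof}

\section{Paired cycles}\label{paired:sec}

We now prove Proposition~\ref{main:prop}. Let $\calT$ be a minimal triangulation of $M$, with $n$ tetrahedra and dual spine $P$. By Corollary~\ref{fibre:cor} we may assume that no edge of $\calT$ is isotopic to a fibre. Our goal is then
$$n\geqslant\beta(M)+\tau(M)/8.$$

Apply Lemma~\ref{decomp:lem}. We call the cuts (i) and (iii) \emph{stage $1$} and \emph{stage $2$}, and denote by $P_1$ and $P_2$ the skeleta they produce. The graphs $G(P)$, $G(P_1)$ and $G(P_2)$ have the same $6n$ lanes. Let $q$ be the number of tetrahedra that receive quadrilaterals at some stage. Then $n=q+V(P_2)$, and $G(P_2)$ contains $2q$ passes, each belonging to one of the two stages.

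A vertical cycle of $P_2$ with no pass of stage $2$ pushes back to a vertical cycle of $P_1$, and we identify the two. Since $G(P)$ lies on the link of the vertex of $\calT$, the homotopy class of a cycle is the product of the steps of its passes.

\begin{lemma}\label{two:lem}
Every vertical cycle of $P_2$ has at least two passes.
\end{lemma}
\begin{proof}
A cycle without passes is null-homotopic. Suppose that a vertical cycle $\sigma$ has a single pass, with step $cd$ in a tetrahedron $t$. At the stage of this pass, the depth of $\sigma$ is constant. It equals the thickness plus the number of triangles at $c$, and also the thickness plus the number of triangles at $d$. An arc of the graph through the corner $c$ or $d$ of $t$ has smaller depth, so $\sigma$ contains neither of these two arcs.

Slide the pass across $t$ onto the edge $cd$. At the same time, slide the rest of $\sigma$ into its corners until it lies on a small link of the vertex of $\calT$. Since $\sigma$ is simple and avoids the two arcs just mentioned, this is an isotopy. It ends at the edge $cd$, with its passage through the vertex replaced by an embedded arc in the link. Hence $cd$ is isotopic to a fibre, against our assumption.
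\end{proof}

\paragraph{Counting passes}
Using Lemma~\ref{elem:lem}, choose a family $\calC$ of disjoint vertical cycles: three in each triangle, and one in each exceptional monogon with $p\geqslant3$. In a triangle without vertices, take the three lanes of one singular circle.

Let $v$ be the number of vertices of $P_2$ lying in triangles. Let $u$ be the number of \emph{unused} passes, those on no cycle of $\calC$. Set
$$r=\sum_{\sigma\in\calC}\big(\#\{\text{passes of }\sigma\}-2\big),$$
a sum of non-negative terms. Then $2q=2|\calC|+r+u$. Lemma~\ref{elem:lem} and the additivity of $\beta$ give $V(P_2)-v+|\calC|\geqslant\beta(M)$. Therefore
\begin{equation}\label{excess:eq}
n-\beta(M)\geqslant v+\frac{r+u}2 .
\end{equation}

Call $\sigma\in\calC$ \emph{paired} if it has exactly two passes, these have the same stage and the same thickness, and the two opposite passes are the only passes of some $\sigma'\in\calC$. We call $\sigma'$ the \emph{partner} of $\sigma$. The case $\sigma'=\sigma$ is allowed.

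\begin{lemma}\label{unpaired:lem}
At most $4r+2u$ cycles of $\calC$ are not paired.
\end{lemma}
\begin{proof}
Call a cycle \emph{defective} if it has more than two passes, or if one of its opposite passes is unused. By Lemma~\ref{parity:lem} at stage $2$, a cycle with one pass of each stage is defective.

Let $\sigma$ be neither paired nor defective. It has two passes of the same stage $j$. Let $\sigma'\in\calC$ contain the pass opposite to a thinnest one. If $\sigma'$ has a pass of a later stage, it is defective by the previous remark. Otherwise $\sigma'$ is a vertical cycle of $P_j$. Lemma~\ref{parity:lem} then shows that the two thicknesses agree and that $\sigma'$ contains both opposite passes. As $\sigma$ is not paired, $\sigma'$ has a third pass, and is again defective.

So every unpaired cycle is defective, or contains a pass opposite to a pass of a defective cycle. A defective cycle with $m\geqslant3$ passes accounts in this way for at most $m+1\leqslant4(m-2)$ cycles. There are at most $u$ defective cycles with two passes, and each accounts for at most two cycles.
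\end{proof}

\begin{lemma}\label{circle:lem}
In a triangle without vertices, the three cycles of $\calC$ are not all paired.
\end{lemma}
\begin{proof}
Suppose they are. Call them $\sigma_1,\sigma_2,\sigma_3$, and let $K$ be the singular circle under them. Each prism carries one pass, so $K$ runs through six prisms. Their passes spell a cyclic word in which each of the letters $1,2,3$ occurs twice.

Let $\sigma_1$ have its passes in the tetrahedra $t$ and $t'$, at stage $j$, and let $\sigma'$ be its partner. In both $t$ and $t'$, the pass of $\sigma'$ goes from one to the other of the two corners visited by $\sigma_2$ and $\sigma_3$ in that prism. The rest of $\sigma'$ consists of two arcs without passes, each joining $t$ to $t'$. Let $\lambda$ be one of the two arcs of $K$ from $t$ to $t'$.

\smallskip
\emph{Claim. Suppose that $\lambda$ contains no vertex of $P_j$. Then the arc $\alpha$ of $\sigma'$ that starts at the corner of $t$ on $\sigma_2$ ends at the corner of $t'$ on $\sigma_2$. Moreover, the loop formed by $\lambda$ and $\alpha$ is homotopic to a power of the fibre.}
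\smallskip

The shadow of $\sigma'$ at stage $j$ crosses $\sigma_1$ exactly twice, at $t$ and at $t'$. Both curves are homotopic to the fibre in the torus or annulus containing them. So each of the two arcs of the shadow leaves $\sigma_1$ and returns to it on the same side. Together with an arc of $\sigma_1$, it thus forms a loop that can be pushed off $\sigma_1$, and such a loop is homotopic to a power of the fibre.

Along $\lambda$, one side of $\sigma_1$ lies over the face of $P_j$ between $\sigma_1$ and $\sigma_2$, and the other over the face between $\sigma_1$ and $\sigma_3$. At $t$ and at $t'$, the shadow enters the first of these exactly where $\sigma'$ is at the corner on $\sigma_2$. The claim follows. It holds for any numbering of the three cycles.

\smallskip
Suppose first that two equal letters are adjacent, say the two letters $1$. Then we can take $\lambda$ to be a single edge of $S(P)$. It is dual to a face of $\calT$ that contains both steps of $\sigma'$, and these are the same edge of that face. By the claim, $\sigma'$ takes this step once in each direction. So $\sigma'$ is null-homotopic, which is absurd.

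Hence no two equal letters are adjacent, and it follows that each letter alternates with some other letter. Number the cycles so that the stage $j$ of $\sigma_1$ is the latest of the three, and so that $2$ alternates with $1$. Let $i\leqslant j$ be the stage of $\sigma_2$. The circle $K$ contains no vertex of $P_j$, so the claim applies.

The arc of $\sigma_2$ over $\lambda$ has exactly one pass. We close it up with $\alpha$ to get an inner curve $\omega$ for stage $i$, as follows. If $i<j$, both arcs lie in $G(P_1)$ and meet at nodes of $t$ and $t'$, so we take their union. If $i=j$, let $x$ be the common thickness at $t$ and $t'$. At both ends, $\alpha$ lies exactly $x$ sheets deeper than $\sigma_2$. We move $\alpha$ to the inner side of the sheet $x$ levels further out, where it joins $\sigma_2$ within the innermost triangles at the two corners.

In both cases $\omega$ has a single pass, and by the claim it is homotopic to a power of the fibre. The opposite pass lies on the partner of $\sigma_2$, which is a vertical cycle of $P_i$. This contradicts Lemma~\ref{parity:lem}.
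\end{proof}

\begin{proof}[Proof of Proposition~\ref{main:prop}]
There are at least $\tau(M)$ triangles, and at most $v$ of them contain vertices. Each of the others contains an unpaired cycle. By Lemma~\ref{unpaired:lem} and \eqref{excess:eq},
$$\tau(M)\leqslant v+4r+2u\leqslant8\big(n-\beta(M)\big).\qedhere$$
\end{proof}

\section{Long edges}\label{long:sec}

This section proves Lemma~\ref{five:lem}. As in \cite{AM}, we select a minimal triangulation by a second minimality condition and then examine how an edge can occur twice in a tetrahedron.

Among the minimal triangulations of $M$, choose one that minimizes $\sum_e|\varphi(e)|$. Let $w>0$ be the largest value of $|\varphi(e)|$, and call an edge \emph{long} if it attains this value. In a tetrahedron containing a long edge, $\varphi$ assigns heights in $[0,w]$ to the four vertices. We call a vertex \emph{low}, \emph{high} or \emph{middle} if its height is $0$, $w$ or in between.

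Around a long edge $e$ there is a cyclic sequence of \emph{slots}, the occurrences of $e$ in tetrahedra, separated by faces. Such a face is called low, high or middle according to its third vertex. A low or high face has exactly one long edge besides $e$, its \emph{second edge}.

\paragraph{Double tetrahedra}
No face is a cone, so two long edges of a tetrahedron with a common endpoint are never identified. Suppose that $e$ occurs more than once in a tetrahedron $t$. Then $t$ has low vertices $0,1$ and high vertices $2,3$, and we may assume that $e=02=13$. We say that $t$ is \emph{double at $e$}. We record five facts.

\smallskip
(a) \emph{A tetrahedron is double at no more than one edge.} Suppose that also $03=12$. The faces $012$ and $013$ are distinct, since otherwise the edge $01$ would be identified with its reverse. Their union, pulled apart at the vertex, is an embedded closed surface with two vertices, three edges and two triangles. This is a projective plane, which $M$ does not contain.

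\smallskip
(b) \emph{Consecutive slots around $e$ belong to different tetrahedra.} The edge $e$ does not have degree $1$. Gluing $012$ to $013$, or $023$ to $123$, so as to match the two occurrences of $e$ would reverse the edge $01$ or $23$.

\smallskip
(c) The two slots of a tetrahedron $t$ double at $e$ divide the others into two non-empty \emph{gaps}. \emph{Each gap runs from a high face to a low face, and these two faces have the same second edge.} Indeed, the permutations $(0,2,1,3)$ and $(1,3,0,2)$ have the same sign, and $M$ is orientable. So, turning around $e$ in a suitable direction, we cross one slot from $012$ to $023$ and the other from $013$ to $123$. One gap then runs from $023$ to $013$, with second edge $03$. The other runs from $123$ to $012$, with second edge $12$.

\smallskip
(d) \emph{If a gap is a single slot, the tetrahedron of that slot is double at the second edge, and hence is not double at $e$.} This follows from (c) and (a).

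\smallskip
(e) \emph{If a long edge has degree at most $4$ and no tetrahedron is double at it, then it has degree $4$ and the faces around it are low, low, high, high, in this order.} Degree $3$ would allow a $3$-$2$ move. In degree $4$, a $4$-$4$ move replaces the edge by either of the other two diagonals of its octahedron. By our choice of triangulation, both diagonals must be long.

\begin{proof}[Proof of Lemma~\ref{five:lem}]
Suppose that every long edge lies in at most four distinct tetrahedra.

Assume first that no tetrahedron is double. Then (e) applies to all long edges, and no tetrahedron containing one has a middle vertex. In these tetrahedra, the normal discs separating low from high vertices form a closed two-sided surface meeting each long edge once. Each vertex of this surface lies in two triangles and two quadrilaterals, so each component has positive Euler characteristic. We obtain a non-separating sphere, a contradiction.

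So some tetrahedron is double. If all gaps were single slots, then by (d) every face of a double tetrahedron would be glued to a double tetrahedron. All tetrahedra would be double, and low vertices would never be identified with high ones. This is impossible, since the triangulation has one vertex.

Hence there is a tetrahedron $t$, double at some $e$, having a gap of at least two slots. Let $g$ be the second edge at the ends of this gap, and let $t_1$ and $t_2$ be the tetrahedra of its first and last slots. Around $g$, the only slot of $t$ lies between slots of $t_1$ and $t_2$.

\smallskip
\emph{Case 1: neither $t_1$ nor $t_2$ is double at $g$.} Then $t_1\neq t_2$, since $g$ does not have degree $2$. All other slots around $g$ belong to a single further tetrahedron, so by (b) there is at most one of them. Now (e) applies to $g$. The slot of $t$ lies between a low and a high face, so each of $t_1$ and $t_2$ has three vertices at the same height.

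Around $e$, the slot of $t_1$ therefore lies between two high faces and that of $t_2$ between two low faces. The gap must contain a slot of a fourth tetrahedron $t_3$. The other gap can contain only slots of $t_3$, so by (b) it is a single slot. But then $t_3$ is double at $e$, contradicting (d).

\smallskip
\emph{Case 2: one of $t_1,t_2$ is double at $g$.} By symmetry we may suppose that it is $t_1$. Then $t_1$ has a single slot around $e$, which runs from a high face to a low face with second edge $g$. The rest of the gap is non-empty and runs between two low faces, both with second edge $g$. It is not a single slot, for that would produce a cone. By (b) it involves two new tetrahedra $t_3$ and $t_4$.

The other gap can contain only slots of $t_3$ and $t_4$, and any tetrahedron occurring in it is double at $e$. By (d) this gap is not a single slot, so it consists of one slot of each. Each of these two slots lies between a low and a high face. The gap thus begins and ends with a high face, contradicting (c).
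\end{proof}

\appendix
\section{On normal surfaces and elementary blocks}

\begin{proof}[Proof of Lemma~\ref{normal:lem}]
Choose a cell structure on $P$ in which $S(P)$ and $\partial P$ are subcomplexes. The dual decomposition of $U$ has a \emph{rod}, that is an $I$-fibre, over the centre of each 2-cell and over the midpoint of each edge of $\partial P$. It has a polygon dual to each edge and a 3-cell dual to each 0-cell.

Push $\Sigma$ into $U$, with $\partial\Sigma$ transverse to the $I$-fibres of the cusps. Among such surfaces isotopic to $\Sigma$, minimize first the number of points on rods, and then the number of components of intersection with the polygons. By incompressibility and irreducibility, $\Sigma$ meets the polygons in arcs and the 3-cells in discs.

If one of these met a rod twice, there would be a disc, with interior disjoint from $\Sigma$, bounded by an arc in $\Sigma$ and a segment of a rod. For an interior rod, this disc gives an isotopy that removes two points. For a rod in a cusp, it shows that one annulus of $\Sigma$ cuts off a plain monogon. Both are excluded.

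The boundary of each disc therefore follows a simple cycle in the link of the corresponding 0-cell, or the whole link if the 0-cell is on $\partial P$. This means that $\Sigma$ is normal.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{elem:lem}]
Let $H$ be an annular side containing no vertical cycle. Then some arc joins the two components of $\partial H$ and misses $G(P)$. It lies over a path in a face of $P$. The $I$-bundle over this path is a singular disc, bounded by the arc, two $I$-fibres in cusps, and a second path in the frontier of $U$.

In a triangle, the second path would join the two sides other than $H$, which is impossible. If there is a single cusp, the boundary of the singular disc crosses the core of the cusp twice in the same direction. This is impossible in a crown, and in an exceptional monogon it forces $p=2$. So in triangles, crowns and exceptional monogons with $p\geqslant3$, every annular side contains a vertical cycle.

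In a triangle or a crown the fibre is not a proper power. A vertical cycle lying over a singular circle therefore covers it once. By orientability, the three lanes of that circle are then separate closed curves, and all three are vertical cycles. This proves (1).

For (2), attach a 2-handle along the cusp and cap off with a ball. The result is $L(p,q)$. The union of $P$ with the core of the handle is a simple polyhedron whose complement consists of balls. Hence $V(P)\geqslant c(L(p,q))$.

Statement (3) now follows in all cases except the crown, because the remaining elementary blocks have $\beta\leqslant0$. Let $N$ be a crown, with annular side $H$ and toric side $T$, and suppose that $V(P)+b(P)\leqslant2$. By the above, no singular circle has a vertical cycle over it. So $V(P)=1$, $b(P)=1$, and the vertical cycle in $H$ lies over the figure-eight component of $S(P)$. A trivalent graph has an even number of nodes, so $H$ contains two or four of the corners of the tetrahedron $abcd$ at the vertex.

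Suppose that $H$ contains only $c$ and $d$. Counting lanes on $H$, we see that one loop of the figure-eight joins the faces $acd$ and $bcd$, sending $a$ to $b$. By orientability it fixes $c$ and $d$. The part of $G(P)\cap H$ over the figure-eight thus consists of two loops, homotopic in $N$, joined by an arc. One of these loops is vertical, hence both are, and $b(P)\geqslant2$. This is a contradiction.

Suppose instead that $H$ contains all four corners. Let $Q$ be the union of the faces of $P$ having exactly one side on $T$. This is a closed surface, homologous to $T$ modulo $2$, and it misses the figure-eight. Each singular circle in $Q$ has a lane on $H$ or on a sphere. That lane is not vertical, so the circle is null-homotopic. Each face of $Q$ has its other side on $H$ or on a sphere, so its fundamental group has cyclic image in $\pi_1(N)$.

Capping the faces with singular discs, we write the class of $Q$ as a sum of classes of closed surfaces whose fundamental groups have cyclic image. Such classes vanish in $H_2(N;\mathbb Z/2)$, since $N$ is a thickened torus. The class of $T$ does not vanish, and this last contradiction completes the proof.
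\end{proof}

\end{document}
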